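\documentclass[11pt,letterpaper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{enumitem}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[hypertexnames=false,colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hw}{\widehat{w}}
\newcommand{\hd}{\widehat{\delta}}
\newcommand{\DDG}{\mathrm{DDG}}
\newcommand{\TG}{\mathcal{T}}

\title{Nearly Work-Efficient All-Pairs Shortest Paths\\ in Polylogarithmic Depth}
\author{Claude}
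\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic parallel algorithm that computes all-pairs shortest paths in a real-weighted digraph with $n$ vertices and $m$ edges, or detects a negative cycle, using $\Ot(nm)$ work and $O(\log^3 n)$ depth. The trade-off of Karczmarz and Sankowski [SODA'21] has $\Ot(nm+(n/d)^3)$ work and $\Ot(d)$ depth, so it needs depth about $n^{1/3}$ to be nearly work-efficient on sparse graphs. Our result removes the term $(n/d)^3$ for every $d$. Up to logarithmic factors, the work is optimal for sparse graphs, and optimal for all densities among path-comparison algorithms.

The algorithm is a reduction to $O(\log^2 n)$ min-plus products, each of which has the adjacency matrix of the \emph{input} graph as a factor. Its main ingredient is a procedure that, given shortest path trees of the sites, constructs an additively weighted Voronoi diagram in $O(\log n)$ Bellman-Ford steps. We also obtain:
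\begin{enumerate}[label=(\arabic*)]
\item deterministic algorithms with $\Ot(nm)$ work and polylogarithmic depth for a shortest negative cycle and for a minimum mean cycle,
\item an algorithm with $\Ot(n)$ work and polylogarithmic depth for single-source shortest paths in real-weighted planar digraphs,
\item deterministic strongly polynomial algorithms for a minimum cost-to-time ratio cycle, running in $\Ot(nm)$ time in general graphs and in $\Ot(n)$ time in planar graphs.
\end{enumerate}
\end{abstract}

\section{Introduction}

In the \emph{all-pairs shortest paths problem} (APSP) we are given a directed graph with $n$ vertices and $m$ real-weighted edges, and we want the distance between every two vertices. Sequentially, this takes $\Ot(nm)$ time~\cite{Johnson77,Pettie04,KK26}, where $\Ot(\cdot)$ hides factors polylogarithmic in $n$. This paper asks how far that computation can be parallelized.

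A parallel algorithm is judged by its \emph{work}, the number of operations it executes, and by its \emph{depth}, the length of a longest sequence of operations each of which waits for the previous one. We call an APSP algorithm \emph{nearly work-efficient} if its work is $\Ot(nm)$. The ideal is to have this together with polylogarithmic depth.

Either goal alone is easy. Running the sequential searches from all sources side by side is nearly work-efficient, but has depth $\Ot(n)$. Squaring the adjacency matrix $\lceil\log_2 n\rceil$ times in the min-plus semiring has polylogarithmic depth, but costs $\Ot(n^3)$ work however sparse the graph is. Ullman and Yannakakis~\cite{UY91} interpolated between these extremes for transitive closure, with a randomized algorithm of $\Ot(nm+n^3/d^2)$ work and $\Ot(d)$ depth for any $d\in[1,n]$. Karczmarz and Sankowski~\cite{KS21} obtained $\Ot(nm+(n/d)^3)$ work and $\Ot(d)$ depth for real-weighted APSP, deterministically. Their algorithm becomes nearly work-efficient at depth $n^{2/3}/m^{1/3}$, which is $n^{1/3}$ for sparse graphs.

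\subsection{Our Results and Related Work}

We show that work and depth need not be traded against each other.

\begin{restatable}{theorem}{tapsp}\label{t:apsp}
There is a deterministic parallel algorithm that, given a real-weighted digraph $G$, either reports that $G$ has a negative cycle or computes all distances in $G$ and a shortest path tree from every vertex. It has $O(nm\log^2 n+n^2\log^3 n)$ work and $O(\log^3 n)$ depth.
\end{restatable}

For $m=\Ot(n)$ the work is within logarithmic factors of the output size. Moreover, the algorithm uses the weights only to compare the lengths of two paths. Karger, Koller and Phillips~\cite{KKP93} proved that such algorithms need $\Omega(nm)$ operations, even sequentially. We have not been able to remove the logarithmic factors from the work.

Outside the path-comparison model, Alman and Vassilevska Williams~\cite{AVW26} recently broke the cubic barrier for APSP, and a deterministic $O(n^{2.9931})$-time algorithm for real weights is now known~\cite{EZ26}. These sequential algorithms beat $nm$ when the graph is very dense. They do little for the depth on sparse graphs. Even a polylogarithmic-depth min-plus product with exponent $c$ would only turn the term $(n/d)^3$ of~\cite{KS21} into $(n/d)^c$. The depth required for $\Ot(n^2)$ work would then be $n^{1-2/c}$, which exceeds $n^{0.33}$ for $c=2.99$.

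Theorem~\ref{t:apsp} comes from a reduction that can use any algorithm for the product. Let $W$ be the weighted adjacency matrix of $G$, and write $(X\star W)[s,v]=\min_u\{X[s,u]+W[u,v]\}$.

\begin{restatable}{theorem}{treduction}\label{t:reduction}
Suppose that a deterministic comparison-addition algorithm computes $X\star W$, for any $n\times n$ matrix $X$, with work $M$ and depth $D$. Then the task of Theorem~\ref{t:apsp} can be solved by a deterministic comparison-addition algorithm with $O(M\log^2 n+n^2\log^3 n)$ work and $O(D\log^2 n+\log^3 n)$ depth.
\end{restatable}

In repeated squaring, the sparsity or other structure of $W$ may be lost after the first few products. In Theorem~\ref{t:reduction} the right factor never changes, so its structure can be exploited throughout.

\subsubsection{Applications}

\paragraph{Hop-bounded paths and cycles.}
Karczmarz and Sankowski~\cite{KS21} find a negative cycle with the fewest edges in $\Ot(nm)$ deterministic time. The depth of their algorithm grows linearly with the number of edges of that cycle. Karp's $O(nm)$-time minimum mean cycle algorithm~\cite{Karp78} and the Bellman-Ford algorithm both run in $n$ consecutive steps. We bring the depth of all three computations down to polylogarithmic.

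\begin{restatable}{theorem}{thops}\label{t:hops}
Let $G$ be a real-weighted digraph. Each of the following can be computed deterministically with $\Ot(nm)$ work and $\Ot(1)$ depth:
\begin{enumerate}[label=(\arabic*)]
\item a negative cycle with the fewest edges, if $G$ has a negative cycle;
\item for a given source $s$, the length of a shortest $s\to v$ path with at most $j$ edges, for all $v\in V$ and all $j\le n$, if $G$ has no negative cycle;
\item a cycle of minimum mean weight, if $G$ has a cycle.
\end{enumerate}
\end{restatable}

\paragraph{Planar graphs.}
For real-weighted planar digraphs, the single-source algorithm of~\cite{KS21} has $\Ot(n)$ work and $\Ot(n^{1/6})$ depth. Polylogarithmic depth with near-linear work was known for non-negative integer weights~\cite{KleinS93}. Using Theorem~\ref{t:reduction} inside the framework of~\cite{FR06,KS21}, we obtain it for arbitrary weights.

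\begin{restatable}{theorem}{tplanar}\label{t:planar}
Given a real-weighted planar digraph with its recursive decomposition, one can detect a negative cycle, or compute single-source distances, deterministically with $\Ot(n)$ work and $\Ot(1)$ depth.
\end{restatable}

The decomposition does not depend on the weights, and it is obtained within the same bounds in~\cite[Section~4.1]{KS21}. Through the reductions of Miller and Naor~\cite{MN95}, the bounds carry over to feasible flows and bipartite perfect matchings in planar graphs.

\paragraph{Minimum cost-to-time ratio cycles.}
Parametric search~\cite{Megiddo83} turns low-depth negative cycle detection into a sequential algorithm for this problem (defined in Section~\ref{s:ratio}). It gave the strongly polynomial bounds $\Ot(m^{3/4}n^{3/2})$ for general graphs~\cite{BHK17} and $\Ot(n^{9/8})$ for planar graphs~\cite{KS21}.

\begin{restatable}{theorem}{tratio}\label{t:ratio}
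A minimum cost-to-time ratio cycle can be found by a deterministic strongly polynomial algorithm in $\Ot(nm)$ time, and in $\Ot(n)$ time if the graph is planar.
\end{restatable}

With randomization, the first bound can also be reached by pairing the trade-off of~\cite{KS21} with the recent almost-linear-time algorithm for real-weighted single-source shortest paths~\cite{HLLZ26b}.

\subsection{Further Related Work}

Theorem~\ref{t:apsp} also improves the low-depth end of the known trade-offs for a \emph{single} source and real weights. Bringmann, Hansen and Krinninger~\cite{BHK17} achieve $\Ot(nm+(n/d)^3)$ work and $\Ot(d)$ depth using randomization. For non-negative weights, Hair, Li, Li and Zhang~\cite{HLLZ26a}, improving on~\cite{KNS26}, achieve $O(m^{1+o(1)}+n^{1+o(1)}t^2)$ work and $\Ot(n/t)$ depth. Both work bounds are cubic when the depth is polylogarithmic.

The closest low-depth result that we know of is due to Klein and Subramanian~\cite{KleinS93}. In the form recorded in~\cite[Table~1]{KNS26}, it computes single-source distances for non-negative integer weights at most $L$ with $\Ot(m^2\log L)$ work and $\Ot(\log L)$ depth. For single-source reachability, Kogan and Parter~\cite{KP26} achieve polylogarithmic depth with $\Ot(T^{\omega/2})$ work, where $T$ is the size of the transitive closure and $\omega$ is the matrix multiplication exponent. Another line of research insists on near-linear work for one source and accepts polynomial depth~\cite{CF23,RHMGZ23,ABGS26}. Our results do not improve the bounds in that regime.

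\subsection{Technical Overview}

Like repeated squaring, our algorithm runs in phases, each of which doubles the number of hops $h$ up to which shortest paths are known. Consider what a phase must do for one source $s$. We know the distances $x(z)$ from $s$ to the vertices $z$ that are $h$ hops away, and we want $\min_z\{x(z)+\delta(z,v)\}$ for the vertices $v$ up to $h$ hops further. This is an additively weighted Voronoi diagram with the vertices $z$ as sites. Repeated squaring computes it by inspecting all pairs $(z,v)$, but our budget is only $\Ot(m)$.

\paragraph{Searching all trees at once.}
We store a tree $T_z$ of paths from each vertex $z$, rather than just a row of distances. If a site $z$ owns $v$ in the diagram, then it owns the whole shortest path to $v$. Its cell is therefore a subtree of $T_z$ containing the root. Growing the cells edge by edge is the Bellman-Ford algorithm, which needs as many steps as the trees are deep. We instead descend through the centroid decompositions of all the trees simultaneously.

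A piece of the decomposition of $T_z$ can meet the cell of $z$ only if $z$ owns the root of the piece. Each vertex has one owner. So on each level at most $n$ pieces matter, in all the trees together. We do not know the owners, but it suffices for each vertex to follow the best site it has heard from, because an exact offer from the true owner is never beaten. In round $i$, each vertex looks up its level-$i$ piece in the tree of that site and sends one offer to the centroid of the piece. One ordinary Bellman-Ford step then passes the labels of the centroids to the roots of the next pieces. After $O(\log n)$ rounds the pieces are exhausted and the diagram is complete.

\paragraph{Partially correct trees.}
Shortest paths with at most $h$ hops need not form a tree. We therefore require $T_z$ to be correct only for those vertices whose \emph{unrestricted} distance from $z$ is attained with at most $h$ hops. The rest of the tree may consist of arbitrary paths. Such paths produce offers that are too large, which cannot displace a correct label. One more Bellman-Ford step turns the labels into a tree for the next phase.

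\paragraph{Relation to earlier techniques.}
That graph Voronoi cells are closed under prefixes of shortest paths is classical~\cite{Erwig00}. The same principle drives the pruned searches of Cohen~\cite{Cohen97} and of Thorup and Zwick~\cite{TZ05}. Centroid decompositions are used for point location in planar Voronoi diagrams~\cite{GMWW18}, where the dual of an already computed diagram is decomposed. We decompose the trees of the sites, and use them to construct the diagram. Theorems~\ref{t:apsp} and~\ref{t:reduction} do not use the hub sets on which~\cite{UY91,BHK17,KS21} are built. For Theorem~\ref{t:hops} we do use the deterministic hub sets of~\cite{KS21}, and replace their Bellman-Ford runs by Voronoi computations in layered graphs.

\section{Preliminaries}\label{s:prelim}

The input is a digraph $G=(V,E)$ with weights $w:E\to\R$. We assume $m\ge n\ge 2$; if there are fewer edges, read $m$ as $n$. Loops are allowed, and among parallel edges we keep only the lightest. A \emph{path} may repeat vertices and may be empty. We write $|P|$ for the number of edges (\emph{hops}) of a path $P$, and $w(P)$ for its length. A \emph{cycle} is a non-empty closed path that repeats no vertex except its endpoint. Every closed path decomposes into cycles.

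We write $\delta^j(u,v)$ for the least length of a $u\to v$ path with at most $j$ edges, and $\delta(u,v)$ for the distance, which is defined when there is no negative cycle. A minimum over an empty set is $\infty$. We also use weights in $\R\times\Z$, added coordinatewise and compared lexicographically. Both $\R$ and $\R\times\Z$ are \emph{ordered groups}: $a<b$ implies $a+c<b+c$.

A \emph{tree rooted at $z$} is a subgraph $T_z$ that is an out-tree with root $z$; it need not be spanning. We let $\ell_z(v)$ be the length of the path from $z$ to $v$ in $T_z$, and $\ell_z(v)=\infty$ for $v\notin T_z$.

\paragraph{Parallel model.}
We use the CREW PRAM. A \emph{comparison-addition} algorithm handles real numbers only by unit-cost additions, subtractions and comparisons. All our shortest path and negative cycle algorithms are of this kind. The mean and ratio cycle algorithms also use multiplication and division. Two standard tasks take $O(N\log N)$ work and $O(\log N)$ depth~\cite{Cole88,JaJa92}: sorting $N$ keys, and finding the root, depth and subtree size of every vertex of an $N$-vertex forest given by parent pointers.

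\paragraph{Bellman-Ford steps.}
A \emph{step} takes a vector $f:V\to\R\cup\{\infty\}$ and returns $\min_{uv\in E}\{f(u)+w(uv)\}$ for every $v$. The product $X\star W$ is thus a batch of $n$ steps, one for each row of $X$. A \emph{ranked step} is additionally given a linear order on $V$. Along with each finite minimum, it returns the first vertex $u$ in this order that attains it. A \emph{ranked product} is a batch of $n$ ranked steps, each with its own order.

\begin{observation}\label{o:ranked}
A ranked product can be computed with $O(nm)$ work and $O(\log n)$ depth. Under the assumption of Theorem~\ref{t:reduction}, it can be computed with $O(M+n^2\log n)$ work and $O(D+\log n)$ depth.
\end{observation}
\begin{proof}
For the first claim, run a tournament among the incoming edges of each vertex, for each row.

For the second, let $r(u)\in\{1,\ldots,n\}$ be the position of $u$ in the order of a given row. Run the assumed algorithm with entries $f(u)+\varepsilon r(u)$, where $\varepsilon$ is a formal symbol. Each number $a+b\varepsilon$ is stored as a pair of reals, and pairs are compared lexicographically. Only finitely many comparisons are made, so this run agrees with the actual run for every sufficiently small real $\varepsilon>0$. Hence each finite output is $a+b\varepsilon$, where $a$ is the minimum and $b$ is the least position of a vertex attaining it. A binary search recovers the vertex from $b$.
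\end{proof}

\paragraph{Centroid decompositions.}
Let $T$ be a rooted tree with at most $N$ vertices. The only \emph{level-$0$ piece} is $T$. In each level-$i$ piece $P$ we choose a \emph{centroid} $c$, that is, a vertex such that each component of $P-c$ has at most half of the vertices of $P$. These components are \emph{level-$(i+1)$ pieces}. Pieces of one level are disjoint, and there are no pieces of level $\lfloor\log_2N\rfloor+1$.

The \emph{root} of a piece is its vertex closest to the root of $T$. It is an ancestor of every vertex of the piece. The vertices of $P$ that are not descendants of $c$, if there are any, form one component of $P-c$, with the same root as $P$. Every other component is rooted at a child of $c$. We let $c_i(T,v)$ be the centroid of the level-$i$ piece containing $v$, and leave it undefined if there is no such piece.

\begin{observation}\label{o:centroid}
The table of all values $c_i(T,v)$ can be computed with $O(N\log^2N)$ work and $O(\log^2N)$ depth.
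\end{observation}
\begin{proof}
The pieces of one level form a forest, in which we compute roots and subtree sizes. In each piece, the vertices whose subtree has more than half of the piece form a path starting at the root. The last vertex of this path is a centroid. Deleting the centroids gives the forest of the next level.
\end{proof}

\section{A Parallel APSP Algorithm}\label{s:apsp}

We first describe the Voronoi procedure, and then use it to double the range of the trees.

\subsection{Voronoi Diagrams from Trees}\label{s:voronoi}

Let $F$ be a digraph with $N$ vertices, weights $w$ in an ordered group, and no negative cycle. We are given a linearly ordered set $Z\subseteq V(F)$ of \emph{sites}. Each site $z$ has a finite \emph{offset} $x(z)$ and a tree $T_z\subseteq F$ rooted at $z$, whose tables $\ell_z(\cdot)$ and $c_i(T_z,\cdot)$ can be accessed in constant time.

A \emph{label} is either $\infty$ or a pair $(a,z)$ consisting of a length and a site. Labels are compared lexicographically. For each vertex $v$, let
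\[
y^*(v)=\min\bigl\{(x(z)+\delta_F(z,v),\,z)\;:\;z\in Z \text{ and $z$ can reach $v$}\bigr\}.
\]

\begin{definition}
If $y^*(v)\neq\infty$, the site in $y^*(v)$ is the \emph{owner} of $v$. A vertex $v$ is \emph{covered} if it has an owner $z$ and $\ell_z(v)=\delta_F(z,v)$.
\end{definition}

\begin{lemma}\label{l:prefix}
Let $v$ be a covered vertex with owner $z$, and let $u$ be a vertex on the path from $z$ to $v$ in $T_z$. Then $y^*(u)=(x(z)+\ell_z(u),z)$.
\end{lemma}
\begin{proof}
Clearly $y^*(u)\le(x(z)+\ell_z(u),z)$. Suppose that the inequality is strict, and let $z'$ be the owner of $u$. Let $R$ be the path from $u$ to $v$ in $T_z$. Adding $w(R)$ to the first component on both sides gives
\[
(x(z')+\delta_F(z',v),\,z')\le(x(z')+\delta_F(z',u)+w(R),\,z')<(x(z)+\ell_z(v),\,z)=y^*(v).
\]
This contradicts the definition of $y^*(v)$.
\end{proof}

Algorithm~\ref{a:voronoi} maintains one label $y(v)$ per vertex. Each of its rounds has a \emph{jump} stage and a \emph{relax} stage. Within a stage, all offers are computed from the labels held at the start of the stage. Each vertex then keeps the smallest of its label and the offers it has received.

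\begin{algorithm}[ht]
\caption{Computing the labels of the covered vertices}\label{a:voronoi}
\begin{algorithmic}[1]
\State $y(z)\gets(x(z),z)$ for all $z\in Z$, and $y(v)\gets\infty$ for all other vertices $v$
\For{$i=0,1,\ldots,\lfloor\log_2N\rfloor$}
  \ForAll{vertices $u$ with $y(u)=(a,z)$ and $c=c_i(T_z,u)$ defined, in parallel} \Comment{jump}
    \State offer $(x(z)+\ell_z(c),\,z)$ to $c$
  \EndFor
  \ForAll{edges $uv$ of $F$ with $y(u)=(a,z)$, in parallel} \Comment{relax}
    \State offer $(a+w(uv),\,z)$ to $v$
  \EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

A jump stage makes at most $N$ offers. By sorting them by recipient, it can be executed with $O(N\log N)$ work and $O(\log N)$ depth. This cost does not depend on the total size of the trees.

\begin{lemma}\label{l:voronoi}
When Algorithm~\ref{a:voronoi} ends, $y(v)\ge y^*(v)$ for every vertex $v$, and $y(v)=y^*(v)$ for every covered vertex $v$.
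\end{lemma}
\begin{proof}
Every finite label ever held by or offered to a vertex $v$ has the form $(x(z)+w(P),z)$ for some $z\to v$ path $P$. So $y(v)\ge y^*(v)$ at all times. Call $v$ \emph{settled} if $y(v)=y^*(v)$. A vertex that is offered $y^*(v)$ becomes settled, and a settled vertex stays settled.

Fix a covered vertex $v$ with owner $z$. We prove the following by induction on $i$.
\begin{quote}
After $i$ rounds, if $v$ belongs to a level-$i$ piece of $T_z$, then the root of that piece is settled. Otherwise $v$ is settled.
\end{quote}
This suffices, because no piece has level $\lfloor\log_2N\rfloor+1$.

The level-$0$ piece has root $z$. By Lemma~\ref{l:prefix}, $y^*(z)=(x(z),z)$, which is the initial label of $z$.

Suppose that the claim holds for $i$, and consider the next round. If $v$ is in no level-$i$ piece, it is already settled and is in no later piece. Otherwise, let $P$ be its level-$i$ piece, with root $r$ and centroid $c$. The vertex $r$ is settled and is an ancestor of $v$ in $T_z$. By Lemma~\ref{l:prefix}, the site in its label is $z$. Hence, in the jump stage, $r$ offers $(x(z)+\ell_z(c),z)$ to $c$. There are three cases.
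\begin{itemize}
\item If $v$ is not a descendant of $c$, then the level-$(i+1)$ piece containing $v$ has root $r$, which is settled.
\item If $v=c$, then the offer equals $y^*(v)$. So $v$ is settled, and it is in no level-$(i+1)$ piece.
\item If $v$ is a proper descendant of $c$, then the offer equals $y^*(c)$ by Lemma~\ref{l:prefix}, and $c$ is settled after the jump stage. The level-$(i+1)$ piece containing $v$ is rooted at the child $c'$ of $c$ that lies on the tree path to $v$. In the relax stage, $c'$ is offered
\[
(x(z)+\ell_z(c)+w(cc'),\,z)=(x(z)+\ell_z(c'),\,z).
\]
By Lemma~\ref{l:prefix} this is $y^*(c')$, so $c'$ is settled.\qedhere
\end{itemize}
\end{proof}

\subsection{The Algorithm}\label{s:doubling}

Give each edge $e$ of $G$ the weight $\hw(e)=(w(e),1)\in\R\times\Z$. If $G$ has no negative cycle under $w$, then it has none under $\hw$. The distances under $\hw$ are then
\[
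\hd(u,v)=(\delta(u,v),\eta(u,v)),
\]
where $\eta(u,v)\le n-1$ is the least number of edges of a shortest $u\to v$ path. For unreachable pairs we set $\eta(u,v)=\infty$. In this subsection the values $\ell_s(v)$ are measured with $\hw$, so the second coordinate of $\ell_s(v)$ is the depth of $v$ in $T_s$.

\begin{definition}
Suppose that $G$ has no negative cycle. A tree $T_s$ rooted at $s$ is \emph{$h$-exact} if $\ell_s(v)=\hd(s,v)$ for every $v$ with $\eta(s,v)\le h$.
\end{definition}

The algorithm maintains a tree $T_s$ for every $s\in V$. Initially $T_s$ consists of the edges leaving $s$, other than a loop. This tree is $1$-exact. We then run one \emph{phase} for each $h=2^0,2^1,\ldots,2^{\lceil\log_2n\rceil-1}$. A phase first computes the centroid decompositions of all current trees. Then it builds a new tree $T'_s$ for all $s$ in parallel, as follows.

\begin{enumerate}[label=(\arabic*)]
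\item Let $Z$ be the set of vertices of depth exactly $h$ in $T_s$, and put $x(z)=\ell_s(z)$ for $z\in Z$. Run Algorithm~\ref{a:voronoi} on $G$ with the weights $\hw$ and the current trees $T_z$. Let $g(v)\in(\R\times\Z)\cup\{\infty\}$ be the length component of the final label of $v$.
\item Put $f(s)=(0,0)$, and $f(v)=\min\{\ell_s(v),g(v)\}$ for $v\ne s$.
\item For each $v\ne s$ with $f(v)\ne\infty$, find an edge $uv$ minimizing $f(u)+\hw(uv)$. If the minimum equals $f(v)$, make $u$ the parent of $v$. Let $T'_s$ consist of $s$ and all vertices whose chain of parents ends at $s$.
\end{enumerate}

The second coordinate of $f$ grows by exactly one from a parent to its child, so the parent pointers form a forest. Thus $T'_s$ is a tree rooted at $s$, and the length of its path to a vertex $v\in T'_s$ is $f(v)$. These facts, and the cost of a phase, do not depend on whether $G$ has a negative cycle. At the end of the phase, every $T_s$ is replaced by $T'_s$.

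\begin{lemma}\label{l:doubling}
Suppose that $G$ has no negative cycle and that all trees are $h$-exact at the start of the phase with parameter $h$. Then every $T'_s$ is $2h$-exact.
\end{lemma}
\begin{proof}
Each offset $x(z)$ is the length of an $s\to z$ path, so
\begin{equation}\label{e:lower}
x(z)+\hd(z,v)\ge\hd(s,v)\qquad\text{for all $z\in Z$ and $v\in V$.}
\end{equation}
Together with Lemma~\ref{l:voronoi}, this gives $f(v)\ge\hd(s,v)$ for all $v$.

We first show that $f(v)=\hd(s,v)$ whenever $\eta(s,v)\le 2h$. If $\eta(s,v)\le h$, this holds because $T_s$ is $h$-exact. So let $h<\eta(s,v)\le2h$. Take a $\hw$-shortest $s\to v$ path, and let $z_0$ be the vertex it reaches after $h$ edges. Then $\eta(s,z_0)=h$, and hence $\ell_s(z_0)=\hd(s,z_0)$. In particular $z_0$ has depth $h$ in $T_s$. So $z_0$ is a site, and it satisfies~\eqref{e:lower} with equality. It follows that $v$ has an owner $z$, and that
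\[
x(z)+\hd(z,v)=\hd(s,v).
\]
The second coordinates of this equality read $h+\eta(z,v)=\eta(s,v)$. Hence $\eta(z,v)\le h$. Since $T_z$ is $h$-exact, $v$ is covered. Lemma~\ref{l:voronoi} now gives $g(v)=\hd(s,v)$.

It remains to show that every $v$ with $\eta(s,v)\le2h$ belongs to $T'_s$. We use induction on $\eta(s,v)$; the case $v=s$ is trivial. Let $v\neq s$. Every edge $uv$ satisfies
\begin{equation}\label{e:parent}
f(u)+\hw(uv)\ \ge\ \hd(s,u)+\hw(uv)\ \ge\ \hd(s,v)=f(v).
\end{equation}
By the previous paragraph, equality holds throughout for the last edge of a $\hw$-shortest $s\to v$ path. So $v$ receives a parent $u$, and~\eqref{e:parent} holds with equality for this $u$ as well. The second coordinates give $\eta(s,u)=\eta(s,v)-1$. By induction $u\in T'_s$, and therefore $v\in T'_s$.
\end{proof}

After the last phase, let $d_s(v)$ be the first coordinate of $\ell_s(v)$, or $\infty$ if $v\notin T_s$. We test whether
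\begin{equation}\label{e:test}
d_s(v)\le d_s(u)+w(uv)\qquad\text{for all $s\in V$ and $uv\in E$.}
\end{equation}
If $G$ has no negative cycle, then by Lemma~\ref{l:doubling} all trees are $n$-exact. They are then shortest path trees, $d_s(v)=\delta(s,v)$, and the test succeeds. If $G$ has a negative cycle $C$, take $s$ on $C$. Since $d_s(s)=0$, applying~\eqref{e:test} along $C$ would give $0\le w(C)$. So the test fails, and we report a negative cycle.

\begin{lemma}\label{l:cost}
The algorithm can be implemented with $O(\log^2n)$ ranked products, and $O(n^2\log^3n)$ further work and $O(\log^3n)$ further depth.
\end{lemma}
\begin{proof}
Consider a relax stage for one source. A finite label has the form $y(u)=((a_u,k_u),z_u)$, and the offer along an edge $uv$ is $((a_u+w(uv),k_u+1),z_u)$. The best offer to $v$ comes from an in-neighbor that minimizes $a_u+w(uv)$, with ties broken by $(k_u,z_u)$. So we sort the labeled vertices by $(k_u,z_u)$, put $a_u=\infty$ for the others, and perform one ranked step. Item~(3) of a phase is one ranked step in the same way. The $n$ sources proceed in lockstep, so a phase needs $\lfloor\log_2n\rfloor+2$ ranked products. The test~\eqref{e:test} needs one more.

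The other operations of a phase are, for each source, one centroid decomposition, $O(\log n)$ sorts of at most $n$ keys, and one computation of roots in a forest. By Observation~\ref{o:centroid}, they take $O(n^2\log^2n)$ work and $O(\log^2n)$ depth in total. There are $\lceil\log_2n\rceil$ phases.
\end{proof}

Combining Lemma~\ref{l:cost} with the two implementations in Observation~\ref{o:ranked} proves both main results.

\tapsp*
\treduction*

\section{Hop-Bounded Paths and Cycles}\label{s:hops}

In this section we prove Theorem~\ref{t:hops}, using the original real weights. The graph may have negative cycles. The values $\delta^j(u,v)$ are defined regardless.

\subsection{Hub Sets}

The notions and the first lemma of this subsection are due to Karczmarz and Sankowski~\cite[Sections~2 and~3]{KS21}. We include the short proofs.

A $u\to v$ path $P$ with $j\ge1$ edges is \emph{minimal} if $w(P)=\delta^j(u,v)<\delta^{j-1}(u,v)$. Equivalently, no $u\to v$ path is better than $P$ in one of length and number of edges, and at least as good in the other. So a non-empty subpath of a minimal path is minimal. Replacing such a subpath by another minimal path with the same endpoints and number of edges preserves the length and the minimality of the whole path.

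A set $H\subseteq V$ is an \emph{$h$-hub set} if, whenever there is a minimal $u\to v$ path with $h$ edges, some such path contains a vertex of $H$.

\begin{lemma}[\cite{KS21}]\label{l:hubs}
Let $H$ be an $h$-hub set. Let $\Pi$ contain one minimal $h$-edge path from $z$ to $v$ for every pair $(z,v)\in H\times V$ that has one. Then any set of vertices that meets all paths of $\Pi$ is a $2h$-hub set. If $G$ has no negative cycle with at most $h$ edges, then every path of $\Pi$ has $h+1$ distinct vertices.
\end{lemma}
\begin{proof}
Take a minimal path with $2h$ edges. Replace its first $h$ edges by a minimal path through some $z\in H$. The $h$ edges that follow this occurrence of $z$ form a minimal path, which we replace by the corresponding path of $\Pi$. This proves the first claim. For the second, a repeated vertex would give a closed subpath with at most $h$ edges. Its length is non-negative, so deleting it would contradict minimality.
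\end{proof}

\begin{fact}[\cite{BRS94}, see {\cite[Section~2]{KS21}}]\label{f:hitting}
Given $k\le n^2$ subsets of $V$ of size $h+1$ each, a set of $O((n/h)\log n)$ vertices that meets all of them can be computed deterministically with $\Ot(kh+n)$ work and $\Ot(1)$ depth.
\end{fact}

Put $\gamma_j=\min_{v\in V}\delta^j(v,v)$. Note that $\gamma_j\le0$, because paths may be empty. The next lemma is a variant of the argument used in~\cite{KS21} to find a shortest negative cycle.

\begin{lemma}\label{l:gamma}
Suppose that $G$ has no negative cycle with at most $h$ edges, and let $H$ be an $h$-hub set. If $\gamma_j<0$, then $\gamma_j=\delta^j(z,z)$ for some $z\in H$.
\end{lemma}
\begin{proof}
Among the closed paths of length $\gamma_j$, take one with the fewest edges. It has at most $j$ edges and is minimal. It contains a negative cycle, so it has more than $h$ edges. Replace its first $h$ edges by a minimal path through some $z\in H$, and rotate the result so that it starts at $z$.
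\end{proof}

\subsection{Extending Hop-Bounded Distances}

For integers $a\le b$, let $G_{a,b}$ be the acyclic graph on $V\times\{a,\ldots,b\}$ with the following edges, for each $a\le i<b$:
\begin{itemize}
\item an edge from $(u,i)$ to $(v,i+1)$ of weight $w(uv)$, for every $uv\in E$;
\item a \emph{waiting} edge from $(v,i)$ to $(v,i+1)$ of weight $0$, for every $v\in V$.
\end{itemize}
For $i\le j$, the distance from $(u,i)$ to $(v,j)$ in this graph is $\delta^{j-i}(u,v)$.

The \emph{$k$-table} of a vertex $s$ lists $\delta^j(s,v)$ for all $v\in V$ and $0\le j\le k$. From it we get a shortest path tree of $G_{0,k}$ rooted at $(s,0)$, by choosing a tight incoming edge for every other reachable vertex. This takes $O(km)$ work and $O(\log n)$ depth.

\begin{definition}
Let $h\le n$ be a power of two. An \emph{$h$-index} consists of an $h$-hub set $H_h$ of size $O((n/h)\log n)$ and, for every $z\in H_h$, the $2h$-table of $z$ and a shortest path tree of $G_{0,2h}$ rooted at $(z,0)$, with its centroid decomposition.
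\end{definition}

\begin{lemma}\label{l:extend}
Given an $h$-index and the $k$-table of a vertex $s$, where $k\ge h$, one can extend the table to the $(k+h)$-table of $s$ with $\Ot(hm)$ work and $\Ot(1)$ depth.
\end{lemma}
\begin{proof}
We run Algorithm~\ref{a:voronoi} on $F=G_{k-h,k+2h}$. The sites are the pairs $(z,i)$ with $z\in H_h$, $k-h\le i\le k$ and $\delta^i(s,z)<\infty$. The offset of $(z,i)$ is $\delta^i(s,z)$. Its tree is the stored tree of $z$, shifted by $i$ layers. The shifted trees are not built: a lookup in one of them is a lookup in the stored tree. Since $F$ has $O(hn)$ vertices and $O(hm)$ edges, the run takes $\Ot(hm)$ work and $\Ot(1)$ depth.

Let $k<j\le k+h$. Every site $(z,i)$ satisfies $0<j-i\le2h$, so its tree contains a shortest path to each vertex of layer $j$ that it can reach. Hence every vertex $(v,j)$ that has an owner is covered. By Lemma~\ref{l:voronoi}, we obtain
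\[
g(v,j)=\min\bigl\{\delta^i(s,z)+\delta^{j-i}(z,v)\;:\;z\in H_h,\ k-h\le i\le k\bigr\}.
\]

We claim that $\delta^j(s,v)=\min\{\delta^k(s,v),g(v,j)\}$. Both terms on the right are at least $\delta^j(s,v)$. Suppose that $\delta^j(s,v)<\delta^k(s,v)$, and take an $s\to v$ path of length $\delta^j(s,v)$ with the fewest edges. It is minimal, and has more than $k$ and at most $j$ edges. Replace its subpath between positions $k-h$ and $k$ by a minimal $h$-edge path through $H_h$. The new path has the same length and number of edges, and visits some $z\in H_h$ at a position $i\in[k-h,k]$. So $g(v,j)\le\delta^j(s,v)$.
\end{proof}

The $1$-table of a vertex can be read off its outgoing edges. Applying Lemma~\ref{l:extend} with the $1$-, $2$-, $4$-, \ldots, $h$-index in turn doubles the table each time. Therefore
\begin{equation}\label{e:table}
\text{\parbox{0.82\textwidth}{given the indices up to $h$, the $2h$-table of any vertex can be computed with $\Ot(hm)$ work and $\Ot(1)$ depth.}}
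\end{equation}

\begin{lemma}\label{l:index}
Let $h\le n$ be a power of two, and suppose that $G$ has no negative cycle with at most $h$ edges. Then the indices up to $h$, and the values $\gamma_1,\ldots,\gamma_{2h}$, can be computed with $\Ot(nm)$ work and $\Ot(1)$ depth. For each negative $\gamma_j$ we also obtain a closed path of length $\gamma_j$ with at most $j$ edges.
\end{lemma}
\begin{proof}
For the $1$-index take $H_1=V$, and compute the $2$-tables directly in $O(nm)$ work. Suppose that the indices up to $q<h$ are known. We build the $2q$-index.

Let $z\in H_q$ and $v\in V$ satisfy $\delta^q(z,v)<\delta^{q-1}(z,v)$. The stored tree path from $(z,0)$ to $(v,q)$ uses no waiting edge, so it is a minimal $q$-edge path of $G$. These paths have total size $O(|H_q|nq)=\Ot(n^2)$. We list them with $\Ot(n^2)$ work and $\Ot(1)$ depth, using pointers to the $2^i$-th ancestors in the trees. Lemma~\ref{l:hubs} and Fact~\ref{f:hitting} then give a $2q$-hub set $H_{2q}$ of size $O((n/q)\log n)$.

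For all $s\in H_{2q}$ in parallel, compute the $2q$-table of $s$ by~\eqref{e:table}. Two more applications of Lemma~\ref{l:extend} with the $q$-index extend it to the $4q$-table. From this table, build the shortest path tree and its centroid decomposition. The total work is $\Ot(|H_{2q}|\cdot qm)=\Ot(nm)$, and the depth is $\Ot(1)$.

There are $O(\log n)$ indices. By Lemma~\ref{l:gamma}, for $j\le2h$ the value $\gamma_j$ is the minimum of $0$ and the entries $\delta^j(z,z)$ with $z\in H_h$. If $z$ attains a negative minimum, the required closed path is the tree path from $(z,0)$ to $(z,j)$ with its waiting edges removed.
\end{proof}

\thops*
\begin{proof}
(1) First check for a negative loop. Then apply Lemma~\ref{l:index} for $h=1,2,4,\ldots$ until some $\gamma_j$ with $j\le2h$ is negative, or $2h\ge n$. The hypothesis of each application is certified by the previous one. Let $j$ be the least index with $\gamma_j<0$. No negative cycle has fewer than $j$ edges. The closed path returned for $\gamma_j$ contains a negative cycle, so it is itself a negative cycle with exactly $j$ edges. If no $\gamma_j$ is negative when $2h\ge n$, then $G$ has no negative cycle.

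(2) Apply Lemma~\ref{l:index} with the largest power of two $h\le n$, and then~\eqref{e:table}.

(3) Fix a number $\Lambda$ larger than all edge weights. Let $\lambda_h$ be the minimum of $\Lambda$ and the mean weights of all cycles with at most $h$ edges. The value $\lambda_1$ is read off the loops, and $\lambda_h$ is the minimum cycle mean once $h\ge n$. We show how to pass from $\lambda_h$ to $\lambda_{2h}$ for a power of two $h<n$.

Subtract $\lambda_h$ from every edge weight. No cycle with at most $h$ edges is now negative, so Lemma~\ref{l:index} gives $\gamma_1,\ldots,\gamma_{2h}$ for the shifted weights. Put $\nu=\lambda_{2h}-\lambda_h\le0$. We claim that
\[
\nu=\min_{1\le j\le2h}\gamma_j/j.
\]
Every cycle $C$ with at most $2h$ edges has shifted length at least $|C|\nu$. Hence a closed path with at most $j\le2h$ edges has shifted length at least $j\nu$, which shows $\gamma_j/j\ge\nu$. If $\nu=0$, the claim follows from $\gamma_j\le0$. If $\nu<0$, some cycle with $j\le2h$ edges has shifted length $j\nu$, and so $\gamma_j/j\le\nu$.

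If $\nu=0$, we keep the cycle found so far, if any. If $\nu<0$, take $j$ with $\gamma_j=j\nu$ and the closed path returned for it. In any decomposition of this path into cycles, each cycle $C$ must have shifted length exactly $|C|\nu$, and hence original mean $\lambda_{2h}$. We take the first cycle that closes along the path, which can be found by sorting its vertices. There are $O(\log n)$ values of $h$, so the bounds follow.
\end{proof}

\section{Planar Graph Algorithms and Ratio Cycles}

\subsection{Single-Source Shortest Paths}

We use the framework of Fakcharoenphol and Rao~\cite{FR06}, in the parallel form given by Karczmarz and Sankowski~\cite{KS21}. A \emph{recursive decomposition} $\TG(G)$ of a planar digraph $G$ is a binary tree of depth $O(\log n)$, obtained by repeatedly splitting along small cycle separators. Its nodes are subgraphs of $G$. The root is $G$, and the leaves have constant size. Each node $H$ has a set $\partial H$ of \emph{boundary vertices}, and $\sum_{H}|\partial H|^2=\Ot(n)$. The decomposition can be computed sequentially in $\Ot(n)$ time.

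If $H$ has no negative cycle, its \emph{dense distance graph} $\DDG_H$ is the complete digraph on $\partial H$ weighted by the distances in $H$. It includes loops of weight zero. For a node $H$ with children $H_1$ and $H_2$, put $Y_H=\DDG_{H_1}\cup\DDG_{H_2}$ and $b_H=|\partial H_1|+|\partial H_2|$. We rely on the following results.

\begin{fact}[{\cite[Sections~4.1--4.3]{KS21}}, building on~\cite{AKPS97,Cohen96,FR06}]\label{f:planar}
Let $H$ be a node of $\TG(G)$ whose two children have no negative cycle.
\begin{enumerate}[label=(\alph*)]
\item $H$ has a negative cycle if and only if $Y_H$ has one. If it has none, then $\DDG_H$ is the restriction to $\partial H$ of the distance matrix of $Y_H$.
\item A Bellman-Ford step on $Y_H$ can be performed by a deterministic comparison-addition algorithm with $\Ot(b_H)$ work and $\Ot(1)$ depth.
\end{enumerate}
Suppose that $G$ has no negative cycle. Let $G^*$ be the union of the leaves of $\TG(G)$ and, for every inner node $H$, the complete digraph on $V(Y_H)$ weighted by the distances in $Y_H$.
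\begin{enumerate}[label=(\alph*),start=3]
\item $G^*$ has $\Ot(n)$ edges and the same distances as $G$. Every finite distance in $G^*$ is attained by a path with $O(\log n)$ edges.
\end{enumerate}
\end{fact}

\tplanar*
\begin{proof}
We process $\TG(G)$ bottom-up, handling all nodes of the same depth in parallel. The leaves are solved directly. Consider an inner node $H$. By Fact~\ref{f:planar}(b), a min-plus product with the adjacency matrix of $Y_H$ takes $\Ot(b_H^2)$ work and $\Ot(1)$ depth. By Theorem~\ref{t:reduction}, the same bounds suffice to detect a negative cycle in $Y_H$ or to compute all its distances. By Fact~\ref{f:planar}(a), we either find that $G$ has a negative cycle or obtain $\DDG_H$.

The total work is $\Ot(n+\sum_Hb_H^2)=\Ot(n)$. The depth is $\Ot(1)$, because $\TG(G)$ has depth $O(\log n)$. If no negative cycle is found, we have computed $G^*$. By Fact~\ref{f:planar}(c), $O(\log n)$ iterations of the Bellman-Ford algorithm on $G^*$ give the distances from the source.
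\end{proof}

\subsection{Minimum Cost-To-Time Ratio Cycle}\label{s:ratio}

Suppose that each edge has a \emph{time} $t(e)>0$ in addition to its weight. A \emph{minimum cost-to-time ratio cycle} is a cycle $C$ minimizing $w(C)/t(C)$. The optimal ratio is smaller than $\lambda$ exactly when the weights $w-\lambda t$ admit a negative cycle. Parametric search exploits this as follows.

\begin{fact}[\cite{Megiddo83}, see {\cite[Section~4.3]{KS21}}]\label{f:megiddo}
Suppose that negative cycles in $G$ can be detected, for arbitrary real weights, by a strongly polynomial parallel comparison-addition algorithm with work $M$ and depth $D$, and by a strongly polynomial sequential algorithm in time $S$. Then a minimum cost-to-time ratio cycle of $G$ can be found in strongly polynomial time $\Ot(M+DS)$. If both algorithms are deterministic, so is the resulting one.
\end{fact}

\tratio*
\begin{proof}
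For general graphs, use the algorithm of Theorem~\ref{t:apsp} in both roles in Fact~\ref{f:megiddo}. Then $M,S=\Ot(nm)$ and $D=\Ot(1)$. For planar graphs, compute a recursive decomposition once, sequentially, and use the algorithm of Theorem~\ref{t:planar} in both roles. Then $M,S=\Ot(n)$ and $D=\Ot(1)$.
\end{proof}

\end{document}
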